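# The Jörgens–Calabi–Pogorelov theorem in a half-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, in every dimension and with no assumption at infinity, the convex solutions of $\det D^2u=1$ in a half-space with quadratic boundary values. They form an explicit finite-dimensional family of rational functions. The classification extends to the densities $x_n^\beta$, $\beta>-1$, and to boundary data carried by a subspace of any dimension. The proof rests on a boundary localization theorem and second derivative estimates that stay uniform as the boundary data degenerate.

## 1. Introduction

Let $n=m+1\ge2$. Write $X=(x,t)\in\mathbb R^m\times\mathbb R$ and $H=\{t>0\}$.

Jörgens, Calabi and Pogorelov [J, Ca, P] proved that the entire convex solutions of $\det D^2u=1$ are quadratic. The corresponding model problem at the boundary is
$$\det D^2u=1\ \text{ in }H,\qquad u(x,0)=\tfrac12|x|^2. \tag{1.1}$$
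It arises from Savin's boundary localization theorem [S1] and underlies his boundary Schauder theory [S2]. Savin observed that it has non-quadratic solutions, such as
$$\frac{x_1^2}{2(1+t)}+\frac12(x_2^2+\dots+x_m^2)+\frac{t^2}2+\frac{t^3}6 .$$
We find all its solutions.

**Theorem A.** *The convex Alexandrov solutions $u\in C(\overline H)$ of (1.1) are exactly the functions*
$$u(x,t)=\tfrac12(x-tb)\cdot(I+tA)^{-1}(x-tb)+at+\int_0^t(t-s)\det(I+sA)\,ds,$$
*where $A\ge0$ is a symmetric $m\times m$ matrix, $b\in\mathbb R^m$ and $a\in\mathbb R$.*

We prove a more general statement. Let $f$ be smooth and positive on $(0,\infty)$. Assume that, for some $\alpha\in(-1,0]$ and constants $C_j$,
$$tf'\ge\alpha f,\qquad |t^jf^{(j)}|\le C_jf\quad(j\ge1),\qquad t^2f(t)\text{ is log-concave}. \tag{F}$$
Examples are $t^\beta$ and $(1+t)^\beta$ for every $\beta>-1$.

For a symmetric matrix $Q\ge0$ put
$$q(p)=\tfrac12p\cdot Qp,\qquad q^*(x)=\sup_p\,(p\cdot x-q(p)).$$
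Thus $q^*$ is a positive definite quadratic form on $\operatorname{Ran}Q$ and is $+\infty$ elsewhere. A *solution with data $(f,Q)$* is a lower semicontinuous convex function $u:\mathbb R^n\to(-\infty,\infty]$, finite on $H$ and infinite on $\{t<0\}$, such that
$$\det D^2u=f(t)\ \text{ in }H\text{ in the Alexandrov sense},\qquad u(x,0)=q^*(x).$$

**Theorem B.** *Assume (F). The solutions with data $(f,Q)$ are exactly those given in $H$ by*
$$u(x,t)=\tfrac12(x-tb)\cdot(Q+tA)^{-1}(x-tb)+at+\int_0^t(t-s)f(s)\det(Q+sA)\,ds, \tag{1.2}$$
*where $A\ge0$ is symmetric, $Q+A>0$, $b\in\mathbb R^m$ and $a\in\mathbb R$.*

Theorem A is the case $f=1$, $Q=I$.

**Corollary C.** *Let $f=t^\beta$ with $\beta>-1$, and let $Q=I$. If $A$ has rank $r\ge1$, then $t^{-(2+\beta+r)}u(0,t)$ has a finite positive limit as $t\to\infty$. Moreover, each of the following conditions forces $A=0$:*

1. *$\liminf_{t\to\infty}t^{-3-\beta}u(0,t)\le0$;*
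2. *$u|_H$ extends to a finite convex function on $\mathbb R^n$.*

### Previous results and what is new

- For $f=t^\beta$, $\beta\ge0$, and $Q=I$, Savin [S3] proved that solutions with $u=O(|X|^{3+\beta-\varepsilon})$ have the form (1.2) with $A=0$. Savin and Zhang [SZ] treated $-1<\beta<0$ under two-sided growth bounds. The exterior versions [JLL, MJ] also assume growth bounds. The introduction of [LLMZ] surveys this literature.
- Without a growth condition, the classification was known for $n=2$, where the partial Legendre transform makes the equation linear. See Figalli [Fi] for $f=1$, and Wang and Zhou [WZ] for $f=(c_1+c_2t)^\beta$, $\beta>-2$.
- The case $f=1$, $Q=0$ corresponds, by the Legendre transform, to entire solutions of the Monge–Ampère obstacle problem with unbounded coincidence set. These were classified by Jin, Tu and Xiong [JTX], following Savin [S0] and Huang, Tang and Wang [HTW].

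To my knowledge, Theorem A is new for every $n\ge3$, and so is Theorem B for every $Q\neq0$. The range $-2<\beta\le-1$ of the planar theorem of [WZ] is not treated here.

### Method

When $A\ne0$, the half-ellipsoid description of sections in [S1] fails at large scales, and the rescaled matrices $Q$ degenerate. So even for Theorem A we need estimates that are uniform in $Q$.

We use sections that touch $\partial H$ at a single point (§2), and show that they localize in the variables $(\nabla_xu,t)$ (§3). We then find two families of subsolutions of the linearized equation (§4). The first comes from shears of $u$, and the second from the level sets of $u^*-q$. They bound $D_x^2u$ from above and from below (§5). Evaluating their suprema at infinity makes the two bounds coincide (§6).

The barriers are modelled on [TW, S1, LS]. Estimating the curvature of level sets by viewing a graph from the side is an idea of Savin [S0, S3]. The use of doubling along lines is in the spirit of [FM]. Attaining a supremum in a rescaled limit is a device also used in [JT, LLMZ].

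### Standard facts

Facts (a)–(c) can be found in [Fi], and (b) is due to Caffarelli [C]. For (d) see [R, §8].

**(a)** The comparison principle holds. On a bounded convex domain $\Omega$,
$$(\operatorname{osc}_\Omega u)^n\ge c_n|\Omega|^2\inf_\Omega\det D^2u.$$
If $u=0$ on $\partial\Omega$, Alexandrov's estimate gives $|u|^n\le C_n(\operatorname{diam}\Omega)^{n-1}\operatorname{dist}(\cdot,\partial\Omega)\int_\Omega\det D^2u$.

**(b)** If $\det D^2u$ lies locally between positive constants, then the set where $u$ agrees with a supporting plane is a point or has no interior extreme point.

**(c)** Strictly convex solutions with smooth positive density are smooth. In a section comparable to the unit ball, $(D^2u)^{-1}$ and the derivatives of $u$ of order at least two satisfy interior bounds depending only on bounds for the density, its reciprocal and its derivatives.

**(d)** For a lower semicontinuous convex function, the slope at infinity along a ray starting in its domain depends only on the direction of the ray. If one nonempty closed sublevel set is bounded, then all are.

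*Universal* constants $c,C>0$ depend only on $n$ and the constants in (F). **They never depend on $Q$.** We write $\approx$ for comparability up to such constants.

## 2. Sections touching the boundary

Let $u$ be a solution with data $(f,Q)$. By (F), we have $f(st)\le s^\alpha f(t)$ for $s\le1$, and $f(st)\ge s^\alpha f(t)$ for $s\ge1$.

**Lemma 2.1.** *The function $u$ is smooth in $H$, with $D^2u>0$. If $\ell$ is a tangent plane at a point of $H$, then $u-\ell$ has compact sublevel sets. Each $u(\cdot,t)$, $t>0$, is superlinear.*

*Proof.* Let $\ell$ support $u$ at a point of $H$, and let $\Sigma=\{u=\ell\}$.

Suppose $\Sigma$ contains a ray with direction $e$. By (d), $u-\ell\geq 0$ is bounded on $B+[0,\infty)e$ for any ball $B\Subset H$. But by (a), the $n$-th power of its oscillation on $B+[R,2R]e$ is at least a multiple of $R^{2+\alpha}$. This is a contradiction, so $\Sigma$ is compact.

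If $\Sigma$ is not a point, it has two extreme points. By (b), both lie in $\{t=0\}$. This contradicts the strict convexity of $q^*$ on its domain. The first two assertions now follow from (c) and (d). The last follows from (d), since $q^*$ is superlinear. ∎

Consequently $(p,t)$, with $p=\nabla_xu$, are global coordinates on $H$, ranging over $\mathbb R^m\times(0,\infty)$. Define
$$w(p,t)=\sup_x\,(p\cdot x-u(x,t)),\qquad W=D_p^2w,\qquad J=-w_{tt}.$$
We always write $u$ and affine functions in the variables $(x,t)$, and other functions on $H$ in the variables $(p,t)$ unless stated otherwise. The usual identities for the partial Legendre transform are
$$\nabla_pw=x,\quad w_t=-u_t,\quad W=(D_x^2u)^{-1},\quad J=f\det W. \tag{2.1}$$
The Hessian metric $g=D^2u$ is
$$g=dx\cdot dp+dt\,du_t=dp\cdot W\,dp+J\,dt^2. \tag{2.2}$$

The function $w(p,\cdot)$ is concave on $[0,\infty)$, with $w(p,0)=q(p)$. It is upper semicontinuous by the compactness in Lemma 2.1, hence continuous. Therefore
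$$h:=w-tw_t-q=X\cdot\nabla u-u-q(p)$$
satisfies $h(p,0+)=0$ and $h_t=tJ>0$.

For $P=(p_0,T)$ with $T>0$, put
$$\ell_P(x,t)=p_0\cdot x-q(p_0)-t\,w_t(P),\qquad S_P=\{u<\ell_P\}.$$
The function $u-\ell_P$ has minimum $-h(P)$, attained at $P$. On $\{t=0\}$ it equals $q^*(x-Qp_0)$. So $S_P$ is a bounded section in $H$ whose closure meets $\partial H$ only at $(Qp_0,0)$.

**Normalization.** Let $h_0=h(P)$ and $M=(h_0W(P)^{-1})^{1/2}$. The *normalization of $u$ at $P$* is $\tilde u=(u-\ell_P)/h_0$, written in the coordinates
$$\tilde t=t/T,\qquad \tilde x=h_0^{-1}M(x-Qp_0-tb_0).$$
Here $b_0$ is chosen so that $\tilde x=0$ at $P$. Then
$$p=p_0+M\tilde p,\qquad \tilde h=h/h_0,\qquad \tilde W=h_0^{-1}MWM,\qquad \tilde Q=h_0^{-1}MQM.$$
Also $\tilde w-w/h_0$ is affine in $\tilde p$ for fixed $\tilde t$, and affine in $\tilde t$ for fixed $\tilde p$. The function $\tilde u$ is a solution with data $(\tilde f,\tilde Q)$, where $\tilde f$ is a constant multiple of $f(T\,\cdot)$. So (F) holds with the same constants.

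We call a solution *normalized* if it has minimum $-1$ at $X_0=(0,1)$ and $D_x^2u(X_0)=I$. Every normalization has this property. For a normalized solution we write $S=S_{(0,1)}=\{u<0\}$.

**Lemma 2.2.** *If $u$ is normalized, then*
$$B_c(X_0)\subset S\subset B_C,\qquad f(1)\approx1,\qquad u\ge c|X|-C,\qquad Q\le CI.$$
*For $0<\nu\leq1$, on $\{u\le-\nu\}$ we have $\operatorname{dist}(\cdot,\partial S)\ge c_\nu$, $D^2u\ge c_\nu I$ and $|D^ju|\le C_{j,\nu}$.*

*Proof.* The restriction of $u$ to $\overline S$ is continuous and vanishes on $\partial S$. At the origin this follows from lower semicontinuity.

By John's lemma, choose affine coordinates in which $B_1\subset S\subset B_n$. In them $t=t_*l$, where $l$ is affine, positive on $S$, and equal to $1$ at the centre. Hence $c\operatorname{dist}(\cdot,\partial S)\le l\le n+1$ on $S$. For some constant $\kappa$, the density becomes
$$\kappa f(t_*l)/f(t_*)\le C\kappa\, l^\alpha .$$
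Since $\alpha>-1$, its integral over $S$ is at most $C\kappa$. It is at least $c\kappa$ on $B_{1/2}$. As $\min u=-1$, fact (a) gives $\kappa\approx1$ and $|u|^n\le C\operatorname{dist}(\cdot,\partial S)$. Applying (c) in $\{u<-\nu/2\}$ gives the interior estimates in these coordinates.

Now return to the original coordinates. We have shown that $S-X_0$ lies between the balls of radii $c$ and $C$ for the norm $|Y|_g=(Y\cdot D^2u(X_0)Y)^{1/2}$. This norm satisfies:

- $|(y,0)|_g=|y|$, by the normalization;
- $|e_n|_g\le C$, because $0\in\overline S$;
- $|Y_n|\le C|Y|_g$, because $S\subset H$.

Thus $|Y|_g\approx|Y|$. So the change of coordinates and its inverse are universally bounded, and $f(1)=\det D^2u(X_0)\approx1$.

Convexity gives $u\ge c|X|-C$. Hence $q(p)=w(p,0)\le C$ for $|p|\le c$, which bounds $Q$. ∎

By the inverse function theorem, a normalized solution satisfies, for a universal $r>0$,
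$$W\approx I,\qquad |D^jw|\le C(j)\qquad\text{on }B_r\times[1-r,1+r]. \tag{2.3}$$
Normalizing at an arbitrary point shows that every solution satisfies
$$Q\le CW,\qquad -CW\le tW_t\le CW,\qquad 0<th_t\le Ch\qquad\text{in }H. \tag{2.4}$$

## 3. Localization

**Lemma 3.1.** *Let $u$ be normalized. Suppose $|p_0|\le R$ and $w\le R$ on $B_{1/R}(p_0)\times[0,1]$. Then $U=u-p_0\cdot x+q(p_0)$ satisfies*
$$U\ge c_R|x-Qp_0|^2-C_Rt\qquad\text{in }\Omega=\{U<1,\ 0<t<1\}.$$
*In particular, $w(p_0,t)\le q(p_0)+C_Rt$ for $0\le t\le1$.*

*Proof.* For $0\le t\le1$ we have $U\ge|x|/R-R$, so $\Omega\subset B_{C_R}$. Since $Q\le CI$,
$$U(x,0)=q^*(x-Qp_0)\ge c|x-Qp_0|^2 .$$
Let
$$\varphi=\varepsilon|x-Qp_0|^2+\Lambda t^{2+\alpha}-(\Lambda+R+1)t.$$
Choose $\varepsilon\le c$ so that the first term is at most $1$ in $\Omega$. Since $f\le Ct^\alpha$ for $t\le1$, we can choose $\Lambda$ so that $\det D^2\varphi\ge f$ there. Then $\varphi\le U$ on $\partial\Omega$. As $U$ is lower semicontinuous, comparison gives $\varphi\le U$ in $\Omega$.

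The last assertion follows because $w(p_0,t)-q(p_0)=-\inf U(\cdot,t)$. ∎

By Lemma 2.2, this applies with $p_0=0$ and universal $R$. Using also the concavity of $w(0,\cdot)$, we obtain for normalized solutions
$$|x|^2\le Ct\ \text{ in }S\cap\{t\le1\},\qquad t\le w(0,t)\le Ct\ \text{ for }0\le t\le1. \tag{3.1}$$

Put $k(p,t)=w_t(p,0+)-w_t(p,t)$. For a normalized solution, $1\le k(0,1)\le C$ and $k_t(0,1)=f(1)\approx1$. So every solution satisfies $k\approx h/t$ and $tk_t\ge ck$. Integrating,
$$k(p,t)\le(t/T)^c\,k(p,T)\qquad(0<t\le T). \tag{3.2}$$
In particular,
$$h(p,t)/t\to\infty\quad\text{and}\quad w_t(p,t)\to-\infty\qquad\text{as }t\to\infty. \tag{3.3}$$

**Lemma 3.2.** *Let $u$ be normalized and $w(p,1)\le R$. Then $|p|\le C_R$, and*
$$w(p',t)\le q(p')+C_Rt\qquad\text{for }|p'-p|\le c_R,\ 0\le t\le1 .$$

*Proof.* Let $u^*$ be the full Legendre transform. For $Y'=(p',s')$ put
$$V(Y')=u^*(Y')-Y'\cdot X_0=\sup_{t\ge0}\,\big(w(p',t)+s'(t-1)\big).$$
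This convex function is finite on $\mathbb R^n$ by (3.3). Since $u\le0$ on $B_c(X_0)$, we have $V\ge c|Y'|$. So $\Omega=\{V<R+1\}$ lies in $B_{C_R}$. At $Y=(p,s)$ with $s=-w_t(p,1)$, we have $V(Y)=w(p,1)\le R$.

Let $d=\operatorname{dist}(Y,\partial\Omega)$, and let $e$ be the outer unit normal at a closest boundary point. Let $\Gamma$ be the convex hull of $B_\rho$ and the point $e/(2d)$. Take $\rho=c_R$ so small that $\xi\cdot(Y'-Y)\le\frac12$ for all $\xi\in\Gamma$ and $Y'\in\Omega$.

For each $\xi\in\Gamma$, the function $V(Y')-\xi\cdot Y'$ then has a minimum inside $\Omega$. Thus $X_0+\Gamma\subset\partial u^*(\Omega)\subset\overline H$, and $\nabla u$ maps the interior of $X_0+\Gamma$ into $\Omega$. Therefore
$$\int_{X_0+\Gamma}f\le|\Omega|\le C_R.$$
The set $X_0+\Gamma$ contains the $\rho/2$-neighbourhood of a segment of length $1/(4d)$ starting at $X_0$. On the $\rho/4$-neighbourhood of that segment, $\rho/4\le t\le C(1+1/d)$. So the integral is at least $c_Rd^{-1}(1+1/d)^\alpha$. Since $\alpha>-1$, we get $d\ge c_R$.

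For $|p'-p|<d$ and $0\le t\le1$, it follows that $w(p',t)\le V(p',s)+|s|\le C_R$. Now apply Lemma 3.1. ∎

Define
$$\Delta_t(p,\xi)=w(p+\xi,t)+w(p-\xi,t)-2w(p,t).$$
For a normalized solution and $t\le1$, concavity gives
$$w(p,t)\ge(1-t)q(p)+t\,w(p,1),\qquad\text{where } w(p,1)\ge c|p|. \tag{3.4}$$

**Proposition 3.3 (doubling).** *Every solution satisfies $\Delta_t(p,2\xi)\le C\Delta_t(p,\xi)$ for all $p,\xi\in\mathbb R^m$ and $t>0$.*

*Proof.* The quantity $\Delta_t(p,\cdot)$ increases along rays. By iteration, it suffices to prove the inequality with $1+c$ in place of $2$. Fix a small universal $c_0$.

Suppose first that $\Delta_t(p,\xi)\le c_0h(p,t)$. Normalize at $(p,t)$. Then (2.3) gives $|\xi|\le r/2$, and the inequality follows from (2.3).

Otherwise, by (3.3) there is $T\ge t$ with $\Delta_t(p,\xi)/t=c_0h(p,T)/T$. After normalizing at $(p,T)$, we have $p=0$, $t\le1$ and $\Delta_t(0,\xi)=c_0t$. By (3.1) and (3.4), $w(\pm\xi,1)\le C$. Lemma 3.2 now gives
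$$\Delta_t(0,(1+c)\xi)\le2(1+c)^2q(\xi)+Ct.$$
Both terms are at most $C\Delta_t(0,\xi)$. For the first, this follows from $Q\le CW$. ∎

Write
$$\delta_t(p,p')=w(p',t)-w(p,t)-\nabla_pw(p,t)\cdot(p'-p).$$

**Theorem 3.4 (localization).** *There are universal $1<\kappa_1\le\kappa_2$ such that every normalized solution satisfies*
$$\min\{\delta_t(0,p),\delta_t(p,0)\}\ge ct\min\{|p|^{\kappa_1},|p|^{\kappa_2}\}\qquad(0<t\le1). \tag{3.5}$$
*Moreover, for $0<\theta\le c$,*
$$S_{(0,\theta)}\subset\{|p|\le C\theta^c,\ t\le C\theta\}. \tag{3.6}$$

*Proof.* Fix $t$ and a unit vector $e$. Let $d\mu=e\cdot W(se,t)e\,ds$ on $\mathbb R$. Then
$$\tfrac R2\,\mu\big([s-\tfrac R2,s+\tfrac R2]\big)\le\Delta_t(se,Re)\le R\,\mu([s-R,s+R]).$$
By Proposition 3.3, $\mu$ is doubling with a universal constant. So adjacent intervals of equal length have comparable measure. Hence
$$(1+c)\mu([0,R])\le\mu([0,2R])\le C\mu([0,R]).$$
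For the same reason, the three quantities
$$\Delta_t(0,Re),\qquad \delta_t(0,Re)=\int_0^R(R-s)\,d\mu,\qquad \delta_t(Re,0)=\int_0^Rs\,d\mu$$
are comparable to $R\mu([0,R])$. By (3.1) and (3.4), $\Delta_t(0,R_0e)\ge t$ for a universal $R_0$. Iterating upwards and downwards from $R_0$ proves (3.5).

Lemma 2.2, applied to the normalization at $(0,\theta)$, gives $t\le C\theta\le1$ in $S_{(0,\theta)}$. At the point with coordinates $(p,t)$ we have $u=\delta_t(p,0)-w(0,t)$. So in $S_{(0,\theta)}$, by concavity and (3.2),
$$\delta_t(p,0)<w(0,t)-t\,w_t(0,\theta)\le t\,k(0,\theta)\le Ct\theta^c.$$
Now (3.5) gives (3.6). ∎

## 4. A boundary maximum principle and two families of subsolutions

Let $L=u^{ij}\partial_{ij}$ be the linearized operator, where $(u^{ij})=(D^2u)^{-1}$. By the arithmetic–geometric mean inequality,
$$\varphi\text{ convex and }\det D^2\varphi\ge f\quad\Longrightarrow\quad L\varphi\ge n=Lu. \tag{4.1}$$
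Call a smooth function $\Phi$ *admissible* if $L(t\Phi)\ge0$. This property is preserved by normalization.

**Lemma 4.1.** *There is a universal $\tau\in(0,1)$ with the following property. Put $\gamma=\tau/2$, and for $P=(p_0,T)$ let*
$$K_P=\{u-\ell_P\le-\tau h(P)/4\}.$$
*If $\Phi$ is admissible and bounded above in $S_P$, then*
$$\Phi(p_0,t)\le(1-\gamma)\sup_{S_P}\Phi+\gamma\max_{K_P}\Phi\qquad(0<t\le T).$$

*Proof.* Normalize at $P$. Write $K=K_P$, $\Phi_S=\sup_S\Phi$ and $\Phi_K=\max_K\Phi$. Let
$$\psi=-u-\tfrac t2+\varepsilon|x|^2+\Lambda t^{2+\alpha}.$$
By (3.1), choose $\varepsilon$ so that $\varepsilon|x|^2\le t/8$ in $S\cap\{t\le1\}$. By (4.1), choose $\Lambda$ so that $L\psi\ge0$ there. Finally choose $\tau$ with $\Lambda\tau^{1+\alpha}\le1/8$. In $\Omega=S\cap\{t<\tau\}$ we then have
$$-u-t/2\le\psi\le-u-t/4 .$$
Thus $\psi\le1$, and $\psi\le0$ on $\partial\Omega$ outside $K\cap\{t=\tau\}$. The function $t(\Phi_S-\Phi)$ is a nonnegative supersolution of $L$. The maximum principle gives
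$$t(\Phi_S-\Phi)\ge\tau(\Phi_S-\Phi_K)\psi\qquad\text{in }\Omega .$$
On the curve $\{p=0,\ 0<t\le1\}$ we have $-u=w(0,t)\ge t$. For $t<\tau$ this gives $\psi\ge t/2$, and the claim follows. For $\tau\le t\le1$ the point lies in $K$, and the claim is immediate. ∎

**The first family.** Fix $\varepsilon>0$. For $y\in\operatorname{Ran}Q$ and $b\in\mathbb R^m$, define
$$\Phi_{(y,b)}=\frac{u(x+y+tb,t)+u(x-y-tb,t)-2u(x,t)-2(1+\varepsilon)q^*(y)}{t}.$$
The maps $(x,t)\mapsto(x\pm(y+tb),t)$ preserve volume and $t$. So $\Phi_{(y,b)}$ is admissible by (4.1). Replace $(y,b)$ by $s(y,b)$, divide by $s^2$, and let $s\to0$ and then $\varepsilon\to0$. This shows that
$$\Theta_{y,b}=\frac{(y+tb)\cdot W^{-1}(y+tb)-2q^*(y)}{t} \tag{4.2}$$
is admissible.

**The second family.** Since $h_t>0$, $h(p,0+)=0$ and (3.3) holds, $(p,\lambda)$ with $\lambda=h(p,t)$ are also global coordinates on $H$. They range over $\mathbb R^m\times(0,\infty)$. Define $Z(p,\lambda)$ by
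$$Z(p,h(p,t))=w_t(p,t).$$
The graph of $-Z(\cdot,\lambda)$ is the level set $\{u^*-q=\lambda\}$. Let $E=D_p^2Z$, with derivatives taken at fixed $\lambda$, and regard $E$ as a function on $H$.

**Lemma 4.2.** *For every $\xi\in\mathbb R^m$, the functions*
$$\Phi_\xi=Z(p+\xi,\lambda)+Z(p-\xi,\lambda)-2Z(p,\lambda)\qquad\text{and}\qquad\xi\cdot E\xi$$
*are admissible. Moreover,*
$$Q+tE=W+\frac{\nabla_ph\otimes\nabla_ph}{t^2J}. \tag{4.3}$$

*Proof.* We have $h_t=tJ$ and $\nabla_ph=x-t\nabla_pw_t-Qp$. Differentiating the definition of $Z$ gives
$$Z_\lambda=-1/t,\qquad x=Qp+t\nabla_pZ.$$
Put $\sigma=-Z_\lambda=1/t$ and $\hat Q=\operatorname{diag}(Q,0)$. Substitute into $g=dx\cdot dp-dt\,dZ$, and use $-Z_\lambda\,dt=t\,dZ_\lambda$. In the coordinates $(p,\lambda)$ this gives
$$g=tN,\qquad N:=D^2Z+\sigma\hat Q>0. \tag{4.4}$$
On a level set of $\lambda$ we have $dt=-\nabla_ph\cdot dp/(tJ)$. Comparing (4.4) with (2.2) there proves (4.3).

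The determinant of $g$ is $J^2/f$ in the coordinates $(p,t)$. Hence it is $1/(t^2f)$ in the coordinates $(p,\lambda)$. So $Z$ solves
$$(\det N)^{1/n}=G(\sigma),\qquad G(\sigma)=\sigma F(1/\sigma),\quad F(t)=(t^2f(t))^{-1/n}. \tag{4.5}$$
By (F), $F$ is log-convex, hence convex. Therefore $G$ is convex.

The linearization of (4.5) is
$$\mathcal L\varphi=\operatorname{tr}\big(N^{-1}(D^2\varphi-\varphi_\lambda\hat Q)\big)+n\frac{G'}{G}\varphi_\lambda,\qquad n\frac{G'}G=(n+2)t+t^2\frac{f'}f .$$
We claim that $\mathcal L\varphi=L(t\varphi)$. Both operators annihilate constants, and by (4.4) both have principal part $tg^{-1}$. It therefore suffices to compare them on the coordinates $p_i$ and $\lambda$.

Differentiating the equation for $u$ gives $Lp_i=0$. Also $u^{nj}\partial_jp_i=0$ for $i\le m$. Hence $L(tp_i)=0=\mathcal Lp_i$. From $\lambda=X\cdot\nabla u-u-q(p)$ we get
$$u^{nj}\partial_j\lambda=t,\qquad L\lambda=n+t\frac{f'}f-\frac1t\operatorname{tr}(N^{-1}\hat Q).$$
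So $L(t\lambda)=tL\lambda+2t=\mathcal L\lambda$. This proves the claim.

The translate $Z^+=Z(p+\xi,\lambda)$ also solves (4.5), with corresponding $N^+>0$ and $\sigma^+>0$. By the arithmetic–geometric mean inequality and the convexity of $G$,
$$\begin{aligned}\mathcal L(Z^+-Z)&=\operatorname{tr}(N^{-1}N^+)-n-n\frac{G'(\sigma)}{G(\sigma)}(\sigma^+-\sigma)\\&\ge\frac n{G(\sigma)}\big[G(\sigma^+)-G(\sigma)-G'(\sigma)(\sigma^+-\sigma)\big]\ge0 .\end{aligned}$$
Adding the same inequality for $-\xi$ shows that $\Phi_\xi$ is admissible. So is $\xi\cdot E\xi=\lim_{s\to0}s^{-2}\Phi_{s\xi}$. ∎

## 5. Second derivative estimates up to the boundary

**Theorem 5.1.** *Every solution satisfies, for all $p$, all $0<t\le T$, and all $y\in\operatorname{Ran}Q$, $b\in\mathbb R^m$,*
$$\Theta_{y,b}(p,t)\le C\Big(\frac{q^*(y)}T+T\,b\cdot W(p,T)^{-1}b\Big), \tag{5.1}$$
$$E(p,t)\le C\,\frac{W(p,T)}T. \tag{5.2}$$

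*Proof.* We treat both families at once. Write $z=(y,b)$ with $\|z\|^2=q^*(y)+|b|^2$, or $z=\xi$ with $\|z\|=|\xi|$.

Under normalization at $P=(p_0,T)$ we have
$$\Phi_z=\frac{h_0}T\,\tilde\Phi_{\tilde z},\qquad \tilde y=\frac{My}{h_0},\quad \tilde b=\frac{TMb}{h_0},\quad\tilde\xi=M^{-1}\xi. \tag{5.3}$$
In the two cases, respectively,
$$h_0\|\tilde z\|^2=q^*(y)+T^2\,b\cdot W(P)^{-1}b,\qquad h_0\|\tilde z\|^2=\xi\cdot W(P)\xi. \tag{5.4}$$

Let $\omega(s)\ge0$ be the supremum of $\Phi_z(0,t)$ over $0<t\le1$, over $\|z\|\le s$, and over **all** normalized solutions with the given constants in (F). We will prove that
$$\limsup_{s\to0}\omega(s)/s^2\le C,\qquad\text{with $C$ independent of }\varepsilon. \tag{5.5}$$
By (5.3) and (5.4), the theorem follows on letting $s\to0$ and then $\varepsilon\to0$.

*Step 1: $\omega(s)<\infty$ for $s\le c$.*

Consider first the second family. For $t\le1$ and $\lambda=h(0,t)$ we have $Z(0,\lambda)=w_t(0,t)\ge0$. For $|\xi|\le c$, Lemma 3.2 gives $Z(\pm\xi,\lambda)\le w_t(\pm\xi,0+)\le C$. So $\Phi_\xi(0,t)\le C$.

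For the first family, let $\|z\|\le1$, $x=\nabla_pw(0,t)$ and $\eta=\pm(y+tb)$. Then $|\eta|\le C$, and
$$u(x+\eta,t)-u(x,t)=\sup_p\,\big(p\cdot\eta-\delta_t(0,p)\big).$$
It suffices to bound this by $(1+\varepsilon)q^*(y)+C_\varepsilon t$. Define $\varepsilon'$ by $(1-3\varepsilon')^{-1}=1+\varepsilon$. For $t\ge\varepsilon'$, the bound follows from (3.5).

Let $t\le\varepsilon'$ and $\nu=\min\{\varepsilon',c/|p|\}$. By convexity and Lemma 3.2,
$$x\cdot p\le\frac{w(\nu p,t)-w(0,t)}\nu\le\varepsilon'q(p)+C_\varepsilon t(1+|p|).$$
Together with (3.1) and (3.4), this gives
$$\delta_t(0,p)\ge(1-2\varepsilon')q(p)-C_\varepsilon t(1+|p|).$$
By (3.5) we also have $\delta_t(0,p)\ge ct(|p|^{\kappa_1}-1)$. Average these two inequalities with weights $1-\varepsilon'$ and $\varepsilon'$. Since $\kappa_1>1$,
$$\delta_t(0,p)\ge(1-3\varepsilon')q(p)+t|p|-C_\varepsilon t .$$
This gives the required bound.

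*Step 2: for normalized solutions, $\Phi_z\le C\|z\|^2$ on $K_{(0,1)}$ when $\|z\|\le c$.*

By Lemma 2.2 and convexity, a neighbourhood of $K_{(0,1)}$ of universal size lies in $\{u\le-\tau/8\}$. There $t\approx1$ and the derivatives of $u$ are universally bounded. Since $|y|^2\le Cq^*(y)$, this settles the first family.

On the same neighbourhood, the map $X\mapsto(p,\lambda)$ has bounded derivatives and Jacobian $tf(t)\ge c$. Hence $D^2Z$ is bounded on a neighbourhood of universal size of the image of $K_{(0,1)}$. This settles the second family.

*Step 3: iteration.*

Fix $\rho>1$ with $\vartheta:=(1-\gamma)\rho^3<1$. Let $u$ be normalized and $\|z\|\le s$.

By (2.3) and (5.4), there is a universal $r_0>0$ such that, for $|p|\le r_0$, we have $h(p,1)\le\rho$ and normalization at $(p,1)$ multiplies $\|z\|$ by at most $\rho$. By (5.3),
$$\Phi_z(p,t)\le\rho\,\omega(\rho s)\qquad\text{for }|p|\le r_0,\ t\le1 .$$
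By (3.6), this region contains $S_{(0,\theta)}$ for a universal $\theta>0$.

For $T\in[\theta,1]$, (2.4) gives $h(0,T)\approx1$ and $W(0,T)\approx I$. Apply Step 2 to the normalization at $(0,T)$. For $s\le c$ we get $\Phi_z\le Cs^2$ on $K_{(0,T)}$. In particular, $\Phi_z(0,t)\le Cs^2$ for $\theta\le t\le1$.

For $t\le\theta$, apply Lemma 4.1 with $P=(0,\theta)$. Taking suprema, we obtain, for a small universal $s_0$,
$$\omega(s)\le(1-\gamma)\rho\,\omega(\rho s)+Cs^2\qquad(s\le s_0).$$
Equivalently,
$$\frac{\omega(s)}{s^2}\le\vartheta\,\frac{\omega(\rho s)}{(\rho s)^2}+C.$$
By Step 1, $\omega(s)/s^2$ is bounded on $[s_0,\rho s_0]$. Iterating gives $\limsup_{s\to0}\omega(s)/s^2\le C/(1-\vartheta)$. The constants in Steps 2 and 3 do not depend on $\varepsilon$, so (5.5) follows. ∎

## 6. Proof of the classification

The main point is the following claim.

**Claim.** *Every solution satisfies $W=Q+tA$ for a constant matrix $A\ge0$.*

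We use induction on $m$. For $m=0$ there is nothing to prove.

*Step 1: the matrix $A$.*

Take $b=0$ in (5.1) and let $T\to\infty$. This gives $\frac12y\cdot W^{-1}y\le q^*(y)$ for all $y$. Taking convex conjugates,
$$W\ge Q. \tag{6.1}$$
Taking instead $y=0$ gives $W(p,T)/T\le CW(p,t)/t$ for $t\le T$. So there are $T_j\to\infty$ with
$$A_j:=W(0,T_j)/T_j\to A\ge0.$$

Let $u_j$ be the normalization at $(0,T_j)$, and mark its associated quantities with the index $j$. In these coordinates, a fixed $p$ becomes a point $p_j$ with
$$|p_j|^2=p\cdot A_jp\;\frac{T_j}{h(0,T_j)}\to0, \tag{6.2}$$
by (3.3). By (2.3), it follows that for every $p$,
$$W(p,T_j)/T_j=A_j^{1/2}W_j(p_j,1)A_j^{1/2}\to A. \tag{6.3}$$
Now (5.2) gives $E\le CA$ throughout $H$.

*Step 2: the case $\ker A\neq0$.*

Let $\xi\in\ker A$. From $E\le CA$, (4.3) and (6.1), we get
$$(W-Q)\xi=0\qquad\text{and}\qquad\partial_\xi h=0.$$
The first identity says that $\varphi=\partial_\xi(w-q)$ depends only on $t$. The second says that $\varphi=t\varphi'$. So $\varphi$ is a multiple of $t$. Also $Q$ is positive definite on $\ker A$, since $W>0$.

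A linear change of the variables $p$, with the dual change of $x$, preserves the Claim and multiplies $f$ by a constant. We may therefore assume that $p=(p',p'')$, that $\ker A=\{p''=0\}$, and that $q=\frac12|p'|^2+\bar q(p'')$. Then
$$w=\tfrac12|p'|^2+t\,b'\cdot p'+\bar w(p'',t),\qquad u=\tfrac12|x'-tb'|^2+\bar u(x'',t).$$
The function $\bar u$ is a solution in lower dimension, with boundary values $\bar q^{\,*}$. The Claim follows by induction.

From now on assume $A>0$. By (5.1) and (6.3), $\Theta_{y,b}\le C\,b\cdot A^{-1}b$. So each of the admissible functions $\Theta_{y,b}$ and $\xi\cdot E\xi$ is bounded above on $H$. Let $\Phi$ be one of them, and put $\Phi^*=\sup_H\Phi$.

*Step 3: the rescaled limit of $\Phi$ is the constant $\Phi^*$.*

Let $K_j'=\{u_j\le-\tau/8\}$, and fix a point $(p,t)$. In the coordinates of $u_j$, the set $K_{(p,T_j)}$ is
$$\{u_j-\ell_{(p_j,1)}\le-\tau h_j(p_j,1)/4\}.$$
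By (6.2) and (2.3), the coefficients of $\ell_{(p_j,1)}$ tend to zero and $h_j(p_j,1)\to1$. Since $u_j\ge c|X|-C$, this set lies in $K_j'$ for large $j$. Lemma 4.1 then gives
$$\Phi(p,t)\le(1-\gamma)\Phi^*+\gamma\max_{K_j'}\Phi\qquad\text{for large }j.$$
Since $\Phi(p,t)$ can be taken arbitrarily close to $\Phi^*$, we conclude that
$$\max_{K_j'}\Phi\to\Phi^*. \tag{6.4}$$

By Lemma 2.2, we can pass to a subsequence along which:

- the sets $\{u_j\le-\tau/16\}$ converge to a convex body with interior $\Omega\ni X_0$;
- $u_j\to u_\infty$ smoothly on compact subsets of $\Omega$, with $D^2u_\infty>0$;
- the sets $K_j'$ lie in one compact subset of $\Omega$.

Moreover, $Q_j=T_j^{-1}A_j^{-1/2}QA_j^{-1/2}\to0$.

In the coordinates of $u_j$, the functions $\Theta_{y,b}$ and $\xi\cdot E\xi$ are, respectively,
$$\frac{(y_j+tb_j)\cdot W_j^{-1}(y_j+tb_j)-2q^*(y)/T_j}{t}\qquad\text{and}\qquad \xi_j\cdot E_j\xi_j,$$
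where
$$y_j=T_j^{-1}A_j^{-1/2}y,\qquad b_j=A_j^{-1/2}b,\qquad\xi_j=A_j^{1/2}\xi.$$
By (4.3), they converge smoothly on compact subsets of $\Omega$ to
$$t\,(A^{-1/2}b)\cdot W_\infty^{-1}(A^{-1/2}b)\qquad\text{and}\qquad(A^{1/2}\xi)\cdot E_\infty(A^{1/2}\xi). \tag{6.5}$$

In either case the limit $\Phi_\infty$ satisfies $\Phi_\infty\le\Phi^*$ and $L_\infty\big(t(\Phi_\infty-\Phi^*)\big)\ge0$. By (6.4), it equals $\Phi^*$ at some point of $\Omega$. The strong maximum principle gives
$$\Phi_\infty\equiv\Phi^*\quad\text{in }\Omega. \tag{6.6}$$

*Step 4: $W\ge Q+tA$.*

Evaluate the first function in (6.5) at $X_0$, where $t=1$ and $W_\infty=I$. By (6.6), $\sup_H\Theta_{y,b}=b\cdot A^{-1}b$. Thus, throughout $H$,
$$(y+tb)\cdot W^{-1}(y+tb)\le2q^*(y)+t\,b\cdot A^{-1}b.$$
Take $y=Q\xi$ and $b=A\xi$. This gives
$$(Q+tA)W^{-1}(Q+tA)\le Q+tA,$$
that is, $W\ge Q+tA$.

*Step 5: $W\le Q+tA$.*

Both functions in (6.5) are constant, for all $b$ and $\xi$. Hence $W_\infty=tI$, and the matrix
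$$E_\infty=I+\frac{\nabla_ph_\infty\otimes\nabla_ph_\infty}{t^3J_\infty}$$
is constant.

Work near $X_0$ in the coordinates $(p,t)$. There $J_\infty=f_\infty(t)\,t^m$ is independent of $p$, so
$$\partial_t\nabla_ph_\infty=t\nabla_pJ_\infty=0.$$
On the other hand, $t^3J_\infty$ is strictly increasing in $t$, because $tf_\infty'\ge\alpha f_\infty$. Since $E_\infty$ is constant, this forces $\nabla_ph_\infty=0$, and so $E_\infty=I$.

By (6.6), $\sup_H\xi\cdot E\xi=\xi\cdot A\xi$. Then (4.3) gives
$$W\le Q+tE\le Q+tA.$$
Together with Step 4, this proves the Claim. ∎

**Proof of Theorems A and B.** By the Claim,
$$w(p,t)=\tfrac12p\cdot(Q+tA)p+b(t)\cdot p-\phi(t),$$
with $Q+A=W(0,1)>0$. The equation $w_{tt}=-f\det W$ gives $b''=0$ and $\phi''=f\det(Q+tA)$. Continuity at $t=0$ gives $b(0)=0$ and $\phi(0)=0$. Inverting the partial Legendre transform yields (1.2).

Conversely, take $w$ of this form, with $b$ linear and $\phi$ as above. Since $f$ is integrable near $0$, the function $\phi$ is convex and continuous on $[0,\infty)$. So $u=\sup_p(p\cdot x-w)$ is convex and lower semicontinuous on $\overline H$. It equals $q^*$ on $\partial H$ and is given by (1.2) in $H$. Finally, $\det D^2u=-w_{tt}/\det W=f$. When $Q=I$, the function (1.2) is continuous on $\overline H$. ∎

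**Proof of Corollary C.** If $A$ has rank $r$, then $\det(I+sA)$ is a polynomial of degree $r$ with positive leading coefficient. So the integral in (1.2) is asymptotic to a positive multiple of $t^{2+\beta+r}$. The other terms of $u(0,t)$ are $O(t^2)$, and $2+\beta+r>2$ when $r\ge1$. This proves the first assertion and (1).

For (2), the tangent planes of $u$ in $H$ support the extension. Take the tangent plane at the point with coordinates $(p,s)$ and let $s\to0$. For all $p$ and all $t<0$, the value of the extension at $(0,t)$ is then at least
$$-\tfrac12p\cdot(I+tA)p-t\,b\cdot p+at.$$
This is bounded above in $p$ for every $t<0$ only if $A=0$. ∎
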